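\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\Hom}{Hom}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\ba}{\mathbf a}
\newcommand{\bg}{\mathbf g}
\newcommand{\bh}{\mathbf h}
\newcommand{\bj}{\mathbf j}
\newcommand{\bx}{\mathbf x}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Subvarieties of diagonal hypersurfaces]{On the density of rational curves and other subvarieties on diagonal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

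\begin{abstract}
We prove the Hardy--Littlewood asymptotic formula for the number of linear embeddings of a fixed projective variety of dimension $m\ge1$ in a diagonal hypersurface of degree $k$, once the number of variables exceeds a constant multiple of $k^{m+1}$. This order of magnitude is best possible. For rational curves of degree $\ell\ge2$, it suffices to have $6\ell k(k+1)$ variables. The main ingredient is a sharp mean value estimate for systems without translation invariance, obtained by applying Vinogradov's mean value theorem on a bounded number of arithmetically independent slices.
\end{abstract}

\maketitle

\section{Introduction}

Birch \cite{Bir57}, building on a method of Brauer \cite{Bra45}, proved that a hypersurface of odd degree in sufficiently many variables contains rational linear spaces of any prescribed dimension. Later work has asked how many variables are needed, and how many such spaces there are. For general forms, Brandes \cite{Bra14} gives an asymptotic formula in which the number of variables grows exponentially with the degree. For cubic forms, Wooley \cite{Woo97} found a rational line in $37$ variables. In the smooth case this was lowered to $31$ by Brandes and Dietmann \cite{BD}, and to $23$ by Browning, Chan and Rome \cite{BCR}. Curves of higher degree, and other subvarieties, have mainly been counted over finite fields, with a view to the geometry of their moduli spaces (see \cite{BV} and \cite{Mis}).

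More is known for the diagonal hypersurface
\begin{equation}\label{hyp}
c_1z_1^k+\dots+c_sz_s^k=0,
\end{equation}
in which $k\ge3$ and $c_1,\dots,c_s$ are fixed non-zero integers. Following Arkhipov, Karatsuba and Chubarikov \cite{AKC} and Parsell \cite{Par05}, an asymptotic formula for linear spaces of projective dimension $m$ on \eqref{hyp} was obtained by Parsell, Prendiville and Wooley \cite[Theorem 1.6]{PPW}, with $s$ of order $k^{m+2}$. The theorem of Guo and Zhang \cite{GZ} improves the constant. For lines on cubics, Yeon \cite{Yeo} showed that $19$ variables suffice, and Parsell and Yeon \cite{PY} reduced this to $18$. As the latter authors point out, for lines in degree $k$ their method saves about $k/3$ variables out of a total of order $k^3$. Yet the equations for a line have total degree only $k(k+1)$.

We consider the problem for an arbitrary subvariety. Fix a closed subvariety $Y\subseteq\PP^{d-1}$, defined over $\Q$, of dimension $m\ge1$ and contained in no hyperplane. Let $R=\bigoplus_jR_j$ be its homogeneous coordinate ring over $\Q$, and let $L_j\subset R_j$ be the lattice of classes of integral forms of degree $j$. Thus $L_1=\Z^d$, and we write $|g|$ for the largest absolute value of a coefficient of $g\in L_1$. Put
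\[
\rho_j=\dim R_j,\qquad \rho=\rho_k,\qquad K=k\rho.
\]
Linear forms $g_1,\dots,g_s$ that span $R_1$ define an embedding of $Y$ in $\PP^{s-1}$, and its image lies on \eqref{hyp} precisely when
\begin{equation}\label{system}
c_1g_1^k+\dots+c_sg_s^k=0\quad\text{in }R_k.
\end{equation}
Let $N_s(X)$ be the number of solutions of \eqref{system} with $g_i\in L_1$ and $|g_i|\le X$. When $Y=\PP^1$, this is the counting function of \cite{PY}. When $Y$ is the rational normal curve of degree $\ell$, it counts solutions of \eqref{hyp} in integral polynomials of degree at most $\ell$.

The system \eqref{system} consists of $\rho$ equations of degree $k$ in $sd$ unknowns, so one expects $N_s(X)\sim\sigma X^{sd-K}$. This is impossible when $sd<K$, and $K$ has order $k^{m+1}$. The standard approach is to adjoin the analogous equations of degrees $1,\dots,k-1$, which produces a translation invariant system. Then \cite[Theorem 2.1]{PPW} applies, and requires $s$ to be of order $k^{m+2}$. No sharper estimate for the completed system can change this order, because that system has total degree of order $k^{m+2}$. The same factor $k$ is lost in Waring's problem, which is the case $m=0$. There the asymptotic formula is expected with $O(k)$ variables and known with $O(k^2)$ (see \cite{Woo19}).

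We show that this loss can be avoided whenever $m\ge1$. By Noether normalisation, we may fix algebraically independent $y_0,\dots,y_m\in L_1$ such that $R$ is a finite module over $S=\Q[y_0,\dots,y_m]$. Suppose that this module has $D$ homogeneous generators, all of degree at most $w$, where $w\ge1$. Then
\begin{equation}\label{rho}
\binom{j+m}{m}\le\rho_j\le D\binom{j+m}{m}\qquad(j\ge0).
\end{equation}
For example, one may take $D=w=1$ for a linear space, $D=3$ and $w=2$ for a plane cubic, and $D=\ell^m$ and $w=m$ for the Veronese embedding of $\PP^m$ by forms of degree $\ell$.

\begin{theorem}\label{main}
Suppose that $k\ge3$ and
\[
s\ge18D^2w\,k\binom{k+m}{m}.
\]
Then there are constants $\sigma\ge0$ and $\tau>0$ such that
\begin{equation}\label{AF}
N_s(X)=\sigma X^{sd-K}+O(X^{sd-K-\tau}).
\end{equation}
The same formula holds for the number of those solutions that define embeddings of $Y$. The constant $\sigma$ is the product of the local densities. It is positive if $k$ is odd, and also if at least $\rho_{k-1}$ of the $c_i$ are positive and at least $\rho_{k-1}$ are negative.
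\end{theorem}

By \eqref{rho}, the number of variables required here exceeds the necessary number $K/d$ by a factor that is bounded independently of $k$. No $p$-adic solubility hypothesis is needed. For rational curves we can make the bound an absolute multiple of $K$.

\begin{theorem}\label{curves}
Suppose that $k\ge3$, $\ell\ge2$ and $s\ge6\ell k(k+1)$. Then the number of solutions of \eqref{hyp} in polynomials $z_i\in\Z[t]$, of degree at most $\ell$ and with coefficients in $[-X,X]$, is
\[
\sigma X^{s(\ell+1)-k(\ell k+1)}+O(X^{s(\ell+1)-k(\ell k+1)-\tau}),
\]
for some $\sigma\ge0$ and $\tau>0$. The same formula counts those solutions that parametrise rational normal curves of degree $\ell$. One has $\sigma>0$ if $k$ is odd, and also if at least $k$ of the $c_i$ are positive and at least $k$ are negative.
\end{theorem}

For comparison, the method of \cite{PPW} needs about $\ell k^3$ variables in this problem, while more than $k^2/2$ are necessary. What is optimal in our theorems is the order of growth in $k$. We do not expect the factor $\ell$ to be needed, and our constants are too large to improve the bound $18$ of \cite{PY} for lines on cubics.

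Both theorems rest on a mean value estimate, Theorem \ref{MVT} below. Its proof begins with the shifts and the large sieve familiar from Vinogradov's method. Shifts are also central to Wooley's work on Waring's problem \cite{Woo12}, and to \cite{Yeo} and \cite{PY}. Our departure is that we never complete the system \eqref{system}. Instead we restrict the exponential sum to a bounded number of $m$-dimensional affine slices, and combine the information from these slices by a coprimality argument. Sharp estimates for certain other systems without translation invariance have recently been found by Wooley \cite{Woo26a}, \cite{Woo26b}.

We write $e(z)=e^{2\pi iz}$, and $\|z\|$ for the distance from $z$ to $\Z$. We use multi-index notation, so that $\bx^{\bj}=\prod x_u^{j_u}$, $|\bj|=\sum j_u$ and $\bj!=\prod j_u!$. Implicit constants may depend on $Y$, $k$, $s$, the $c_i$ and $\eps$. There is no loss in taking $X$ to be a large integer.

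\section{Mean value estimates via slicing}\label{sec2}

Let $\T=\Hom(L_k,\R/\Z)$, with its Haar probability measure. A basis of $L_k$ identifies $\T$ with $(\R/\Z)^\rho$. Note that multiplication by a non-zero integer is a measure preserving map of $\T$. The generating function for \eqref{system} is
\[
F(\alpha)=\sum_{g\in L_1,\ |g|\le X}e(\alpha(g^k))\qquad(\alpha\in\T),
\]
and this section is devoted to the following estimate.

\begin{theorem}\label{MVT}
Let $p_0=17D^2wk\binom{k+m}{m}$, or let $p_0=6\ell k(k+1)-2\ell$ if $Y$ is the rational normal curve of degree $\ell\ge2$. Then for each fixed $p\ge p_0$ and $\eps>0$ one has
\[
\int_\T|F(\alpha)|^p\,d\alpha\ll X^{dp-K+\eps}.
\]
\end{theorem}

The only deep result that we use concerns the sums
\[
f_n(\gamma)=\sum_{\bx\in[1,X]^n\cap\Z^n}e\biggl(\sum_{1\le|\bj|\le k}\gamma_{\bj}\bx^{\bj}\biggr).
\]
Put
\[
W_n=\sum_{1\le|\bj|\le k}|\bj|=\frac{nk}{n+1}\binom{k+n}{n}.
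\]
For natural numbers $r$, the $2r$-th moment of $f_n$ over the unit cube is
\[
\ll X^\eps\biggl(X^{rn}+\sum_{j=1}^nX^{(2r-1)j+n-W_j}\biggr).
\]
For $n=1$ this is the main conjecture in Vinogradov's mean value theorem, proved by Wooley \cite{Woo16}, \cite{Woo19} and by Bourgain, Demeter and Guth \cite{BDG}. For $n\ge2$ it is \cite[Theorem 1.1]{GZ}. When $r=W_n$ the term $j=n$ dominates, and so
\begin{equation}\label{VMVT}
\int|f_n(\gamma)|^{2W_n}\,d\gamma\ll X^{2nW_n-W_n+\eps}.
\end{equation}

Fix $\eps$ with $0<\eps<1/4$, and let $1\le\lambda\le X^{1/2}$. Our task is to bound the measure of
\[
\cE(\lambda)=\{\alpha\in\T:\ |F(\alpha)|\ge X^d/\lambda\},
\]
uniformly in $\lambda$. Write
\[
\mu=\lambda X^\eps\qquad\text{and}\qquad Q=\lambda X^{2\eps},
\]
and note that $Q\le X$.

By a \emph{direction} of length $n$ we mean a tuple $\bh\in L_1^n$. Only finitely many directions will occur, and they depend only on $Y$ and $k$. We may therefore fix a constant $C_0$ such that the box
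\[
\cG=\{g\in L_1:\ |g|\le C_0X\}
\]
contains $g-\bx\cdot\bh$ whenever $|g|\le X$ and $\bx\in[1,X]^n\cap\Z^n$. A subset of $\cG$ is called \emph{dense} if it has at least $X^d/\mu$ elements. For each fixed non-zero $v\in L_1$, the box $\cG$ is a disjoint union of $O(X^{d-1})$ progressions with common difference $v$, each of length $O(X)$.

We first show that a large value of $F$ forces many slices $g+\bx\cdot\bh$ to have coefficients near a small set, which does not depend on $\alpha$.

\begin{lemma}\label{slices}
Let $\bh$ be a direction of length $n$. There is a set $\Gamma$ of $O(Q^{2W_n})$ points $\gamma=(\gamma_{\bj})$, depending only on $n$, $k$, $X$ and $\mu$, with the following property. Let $G_{\bh}(\alpha)$ be the set of $g\in\cG$ for which some $\gamma\in\Gamma$ satisfies
\begin{equation}\label{near}
\Bigl\|\frac{k!}{i!\,\bj!}\,\alpha(g^i\bh^{\bj})-\gamma_{\bj}\Bigr\|\le X^{i-k}\qquad(i+|\bj|=k,\ \ 0\le i\le k/2).
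\end{equation}
Then $G_{\bh}(\alpha)$ is dense for every $\alpha\in\cE(\lambda)$.
\end{lemma}

\begin{proof}
Call $\gamma$ and $\gamma'$ \emph{close} if $\|\gamma_{\bj}-\gamma'_{\bj}\|\le X^{-|\bj|}$ for all $\bj$. Let $\Gamma$ be a maximal set of points with $|f_n(\gamma)|\ge X^n/\mu$, no two of which are close. The frequencies of $f_n^{W_n}$ lie in a box with sides $O(X^{|\bj|})$. Hence the multidimensional large sieve \cite[Lemma 5.3]{Vau} and \eqref{VMVT} give
\[
|\Gamma|(X^n/\mu)^{2W_n}\le\sum_{\gamma\in\Gamma}|f_n(\gamma)|^{2W_n}\ll X^{W_n}\int|f_n(\gamma)|^{2W_n}\,d\gamma\ll X^{2nW_n+\eps}.
\]
Thus $|\Gamma|\ll X^\eps\mu^{2W_n}\le Q^{2W_n}$. By maximality, every point at which $|f_n|\ge X^n/\mu$ is close to a point of $\Gamma$.

Now put $\mathcal K(\theta)=\sum_{|z|\le X}e(-\theta\cdot z)$, where $z$ runs over $\Z^d$ and $\theta\in[0,1)^d$. Shifting the variable of summation by $\bx\cdot\bh$, and averaging over $\bx\in[1,X]^n\cap\Z^n$, we obtain
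\[
F(\alpha)=X^{-n}\int_{[0,1)^d}\mathcal K(\theta)\sum_{g\in\cG}\sum_{\bx}e\bigl(\alpha((g+\bx\cdot\bh)^k)+\theta\cdot(g+\bx\cdot\bh)\bigr)\,d\theta.
\]
When $|\bj|\ge2$, the coefficient of $\bx^{\bj}$ in the phase is $\frac{k!}{i!\bj!}\alpha(g^i\bh^{\bj})$, where $i=k-|\bj|$. Let $f^*(g)$ be the maximum of $|f_n(\gamma)|$ over all $\gamma$ having these coordinates for $|\bj|\ge2$. Since $\int|\mathcal K|\ll(\log X)^d$, we find for $\alpha\in\cE(\lambda)$ that
\[
\sum_{g\in\cG}f^*(g)\gg X^{d+n}\lambda^{-1}(\log X)^{-d}.
\]
The terms with $f^*(g)<X^n/\mu$ contribute $O(X^{d+n}/\mu)$, which is negligible. Every term is at most $X^n$, so the set of $g$ with $f^*(g)\ge X^n/\mu$ is dense. Each such $g$ lies in $G_{\bh}(\alpha)$, because $k\ge3$ and $i\le k/2$ imply $|\bj|\ge2$.
\end{proof}

The next lemma converts this information into a bound for $\mes\cE(\lambda)$. For $g\in L_1$ and a direction $\bh$, define
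\[
\cB(g;\bh)=\bigl\{\beta\in\T:\ \|\beta(g^i\bh^{\bj})\|\le2\,k!\,X^{i-k}\ \text{ for }\ i+|\bj|=k,\ 0\le i\le k/2\bigr\}.
\]

\begin{lemma}\label{reduction}
Let $\bh_1,\dots,\bh_M$ be directions of length $n$, not necessarily distinct. Let $\cP$ be a non-empty subset of $\cG^M$, and let $E\ge0$. Suppose that the following conditions hold.
\begin{enumerate}
\item[(i)] Every $\bg=(g_1,\dots,g_M)\in\cP$ satisfies
\[
\mes\bigcap_{a=1}^M\cB(g_a;\bh_a)\ll X^{-K}Q^E.
\]
\item[(ii)] Whenever a dense set $G(\bh)$ is assigned to each direction $\bh$, the number of $\bg\in\cP$ with $g_a\in G(\bh_a)$ for all $a$ is $\gg\mu^{-M}|\cP|$.
\end{enumerate}
Then $\mes\cE(\lambda)\ll X^{-K}Q^{M(2W_n+1)+E}$.
\end{lemma}

\begin{proof}
For $\bg\in\cP$, let $\mathcal A(\bg)$ be the set of $\alpha$ with $g_a\in G_{\bh_a}(\alpha)$ for all $a$. By Lemma \ref{slices} and (ii), each point of $\cE(\lambda)$ lies in $\gg\mu^{-M}|\cP|$ of these sets. Hence
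\[
\mes\cE(\lambda)\ll\mu^M\max_{\bg\in\cP}\mes\mathcal A(\bg).
\]
The set $\mathcal A(\bg)$ is a union of $|\Gamma|^M$ pieces, one for each choice of the $M$ points $\gamma$ in \eqref{near}. If $\alpha$ and $\alpha_0$ lie in the same piece, then $k!(\alpha-\alpha_0)$ lies in every $\cB(g_a;\bh_a)$, since $i!\,\bj!\le k!$. By (i), each piece therefore has measure $O(X^{-K}Q^E)$, and the lemma follows.
\end{proof}

Each slice thus costs $2W_n+1$ in the exponent. With $n=m$ this is $O(k^{m+1})$, so we can afford only a bounded number of slices. To see why this might suffice, suppose that $g$ is a polynomial in $t$ of degree $\ell$, with leading coefficient $z$ of size about $X$, and that $\bh$ consists of the constant polynomial $1$. Suppose also that $\beta$ has already been fixed on the lower powers of $t$. The condition on $\beta(g^i)$ then confines $\beta(t^{\ell i})$ to about $X^i$ intervals of length $X^{-k}$. This is $X^i$ times too many, and it is the reason that a single slice accounts for only part of the total degree $K$. But a second slice, whose leading coefficient is coprime to $z$, singles out $O(1)$ of these intervals as long as $2i\le k$. The following lemma makes this precise.

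\begin{lemma}\label{triangular}
Let $b_1,\dots,b_T$ be fixed elements of $L_k$ that span $R_k$. Let $V_l$ be the $\Q$-span of $b_1,\dots,b_l$, with $V_0=0$, and let $\cS$ be the set of the $\rho$ indices $l$ for which $V_l\ne V_{l-1}$. Let $\cB\subseteq\T$ be measurable. Suppose that for each $l$ there are $u_l,u_l'\in L_k$, non-zero integers $A_l,A_l'$, and a number $Z_l$ with $1\le Z_l\le X^{k/2}$, such that
\[
u_l\equiv A_lb_l,\qquad u_l'\equiv A_l'b_l\pmod{V_{l-1}},
\]
and
\[
\|\beta(u_l)\|+\|\beta(u_l')\|\ll Z_lX^{-k}\qquad(\beta\in\cB).
\]
Then
\[
\mes\cB\ll X^{-K}\prod_{l\in\cS}\Bigl(1+\frac{Z_l\gcd(A_l,A_l')}{|A_l|}\Bigr).
\]
\end{lemma}

\begin{proof}
We claim that for non-zero integers $A,A'$, real $\xi,\xi'$ and $\theta>0$, one has
\begin{equation}\label{two}
\mes\{x\in\R/\Z:\ \|Ax+\xi\|\le\theta,\ \|A'x+\xi'\|\le\theta\}\ll\theta^2+\frac{\theta\gcd(A,A')}{\max(|A|,|A'|)}.
\end{equation}
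After translating by an element of the set and doubling $\theta$, we may suppose that $\xi=\xi'=0$. On taking $\gcd(A,A')x$ as a new variable, we may suppose that $A$ and $A'$ are coprime, and by symmetry that $|A'|\le|A|$. Each $x$ in the set is then within $\theta/|A|$ of a fraction $a/A$ with $\|A'a/A\|\le2\theta$. As $A'$ is invertible modulo $A$, there are at most $1+4\theta|A|$ such residues $a$. This proves \eqref{two}.

Choose a basis $(\omega_l)_{l\in\cS}$ of $L_k$ whose members of index at most $l$ form a basis of $L_k\cap V_l$, for every $l$. Use the numbers $\beta(\omega_l)$ as coordinates on $\T$. For $l\in\cS$ we have $b_l\equiv\kappa_l\omega_l\pmod{V_{l-1}}$ with a fixed non-zero integer $\kappa_l$. Hence $\beta(u_l)$ is the sum of $\kappa_lA_l\beta(\omega_l)$ and a function of the earlier coordinates, and similarly for $\beta(u_l')$. Whatever those earlier coordinates are, it follows from \eqref{two} that $\beta(\omega_l)$ is confined to a set of measure
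\[
\ll Z_l^2X^{-2k}+\frac{Z_lX^{-k}\gcd(A_l,A_l')}{|A_l|}\le X^{-k}\Bigl(1+\frac{Z_l\gcd(A_l,A_l')}{|A_l|}\Bigr).
\]
The lemma follows on integrating out the coordinates from last to first.
\end{proof}

We must be able to find suitable slices inside an arbitrary dense set. For this we use an elementary fact about polynomial congruences, of a well known kind (compare \cite{KS}).

\begin{lemma}\label{values}
Let $P\in\Z[x]$ have degree $i$, where $1\le i\le k$, and leading coefficient $A$. Let $U$ be a natural number with $U\le X^{O(1)}$. Then all but $O(X^{1-\eps/2}/\mu)$ of the integers $x$ in an interval of length $O(X)$ satisfy
\[
|P(x)|\ge|A|(X/Q)^i\qquad\text{and}\qquad\gcd(P(x),U)\le\gcd(A,U)\,Q^i.
\]
The estimate is uniform in $P$.
\end{lemma}

\begin{proof}
The first inequality can fail only within $X/Q$ of a complex root of $P$, and hence for $O(X/Q)$ integers.

For each prime $\varpi$ dividing $U$, let $n_\varpi(x)$ be the least non-negative integer, or $\infty$, which is at least $v_\varpi(x-\xi)$ for every root $\xi\in\overline{\Q}_\varpi$ of $P$. Then $v_\varpi(P(x))\le v_\varpi(A)+i\,n_\varpi(x)$. Consequently
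\[
\gcd(P(x),U)\le\gcd(A,U)\,q(x)^i,\qquad\text{where}\quad q(x)=\prod_{\varpi\mid U}\varpi^{\min(n_\varpi(x),\,v_\varpi(U))}.
\]
If $n\ge1$ and $\varpi^n\mid q(x)$, then $v_\varpi(x-\xi)>n-1$ for some root $\xi$, and this root determines $x$ modulo $\varpi^n$. So for each divisor $q$ of $U$, the integers with $q(x)=q$ lie in at most $k^{\omega(q)}$ residue classes modulo $q$, where $\omega(q)$ is the number of primes dividing $q$. When $q>Q$, each class meets our interval in $O(X/Q)$ integers. The divisor bound gives $\sum_{q\mid U}k^{\omega(q)}\ll X^{\eps/2}$. Thus $q(x)\le Q$ with $O(X^{1+\eps/2}/Q)=O(X^{1-\eps/2}/\mu)$ exceptions.
\end{proof}

We treat rational curves first, since here the slices can be written down explicitly.

\begin{lemma}\label{curvelemma}
Let $Y$ be the rational normal curve of degree $\ell\ge2$. Then
\[
\mes\cE(\lambda)\ll X^{-K}Q^{6\ell k(k+1)-2\ell}.
\]
\end{lemma}

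\begin{proof}
We identify $L_j$ with the set of polynomials in $\Z[t]$ of degree at most $\ell j$, so that $d=\ell+1$. Put $I=\lfloor k/2\rfloor$. All our directions have length $1$. They are the polynomials $1$, $t^\ell$ and $(1+at)^\ell$ with $1\le a<\ell$.

A \emph{star} is a tuple
\[
(g,\ g+x_1t,\ \dots,\ g+x_{\ell-1}t^{\ell-1})\in\cG^\ell.
\]
Its \emph{parameters} are the integers $x_1,\dots,x_{\ell-1}$, together with the coefficient $z$ of $t^\ell$ in $g$. There are $O(X^{2\ell})$ stars. Call an ordered pair of stars \emph{good} if all $2\ell$ parameters have absolute value at least $X/Q$, and if each parameter of the second star has greatest common divisor at most $Q$ with
\[
U=k!\,|x_1\cdots x_{\ell-1}z|^k.
\]
Here $U$ is formed from the parameters of the first star.

We claim that any dense set $G$ contains $\gg(X^{2\ell}\mu^{-\ell})^2$ good pairs. Let $G^*$ consist of those $g\in G$ such that, for each $a$ with $1\le a<\ell$, there are at least $cX/\mu$ integers $x$ with $g+xt^a\in G$. Then $|G\setminus G^*|\ll cX^d/\mu$, so that $|G^*|\ge X^d/(2\mu)$ when the constant $c>0$ is small. To build either star, choose $g\in G^*$ and then choose the $x_a$ with $g+x_at^a\in G$. By Lemma \ref{values} with $P(x)=x$, the conditions on the parameters exclude only $O(X^{d-\eps/2}/\mu)$ choices of $g$ and $O(X^{1-\eps/2}/\mu)$ choices of each $x_a$. There remain $\gg X^{d+\ell-1}\mu^{-\ell}=X^{2\ell}\mu^{-\ell}$ choices for each star, as claimed.

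The maps $g(t)\mapsto t^{\ell j}g(1/t)$ on $R_j$ define an automorphism of $R$, which we call reflection. It preserves $\cG$ and interchanges the directions $1$ and $t^\ell$. Let $\cP$ be the set of tuples made up of
\begin{itemize}
\item a good pair of stars, with direction $1$;
\item the reflection of a good pair of stars, with direction $t^\ell$;
\item one arbitrary element of $\cG$ for each direction $(1+at)^\ell$.
\end{itemize}
Then $M=5\ell-1$ and $|\cP|\ll X^{8\ell+d(\ell-1)}$. The claim shows that condition (ii) of Lemma \ref{reduction} holds.

To verify condition (i), let $\cB$ be the intersection occurring there. We apply Lemma \ref{triangular} to the sequence
\[
1,\,t,\,\dots,\,t^{\ell I},\qquad t^{\ell k},\,t^{\ell k-1},\,\dots,\,t^{\ell k-\ell I},\qquad(1+at)^{\ell k}\quad(1\le a<\ell).
\]
The first two groups contain every monomial of $R_k$ when $k$ is even. When $k$ is odd they omit $\ell-1$ consecutive monomials, and a Vandermonde determinant shows that the third group makes up for these. So the sequence spans $R_k$.

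For $b_l=1$, for $b_l=t^{\ell k}$ and for the third group, $b_l$ is the $k$-th power of a direction. We then take $u_l=u_l'=b_l$ and $A_l=A_l'=Z_l=1$. Next let $b_l=t^{\ell(i-1)+a}$, with $1\le i\le I$ and $1\le a\le\ell$. Using the first star, put
\[
\begin{aligned}
u_l&=(g+x_at^a)^i-g^i,&A_l&=ix_az^{i-1}&&\text{if }a<\ell,\\
u_l&=g^i,&A_l&=z^i&&\text{if }a=\ell.
\end{aligned}
\]
In both cases $u_l$ has leading term $A_lb_l$, and $\|\beta(u_l)\|\ll X^{i-k}$ for $\beta\in\cB$. Define $u_l'$ and $A_l'$ in the same way from the second star, and put $Z_l=X^i$. Then $|A_l|\ge(X/Q)^i$. Since $A_l\mid U$, we also have $\gcd(A_l,A_l')\le\gcd(U,A_l')\le iQ^i$. The corresponding factor in Lemma \ref{triangular} is therefore $O(Q^{2i})$. The second group is handled by reflection, and so (i) holds with
\[
E=2\ell\sum_{i=1}^I2i=2\ell I(I+1).
\]

Finally, one has $2W_1=k^2+k$ and $8+2I(I+1)\le k^2+k$ for $k\ge3$. The exponent supplied by Lemma \ref{reduction} is thus
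\[
(5\ell-1)(k^2+k+1)+2\ell I(I+1)\le6\ell k(k+1)-3\ell,
\]
which suffices.
\end{proof}

For general $Y$, determinants take the place of leading coefficients.

\begin{lemma}\label{generallemma}
For every $Y$ one has $\mes\cE(\lambda)\ll X^{-K}Q^{p_0}$, where $p_0=17D^2wk\binom{k+m}{m}$.
\end{lemma}

\begin{proof}
We shall use the fact that the $j$-th powers of elements of $L_1$ span $R_j$, for every $j$.

Suppose first that $k<4Dw$. Choose $h_1,\dots,h_\rho\in L_1$ whose $k$-th powers form a basis of $R_k$, and regard them as directions of length $1$. Take $M=\rho$ and $\cP=\cG^M$. The conditions $\|\beta(h_a^k)\|\ll X^{-k}$ define a set of measure $O(X^{-K})$, so Lemma \ref{reduction} applies with $E=0$. By \eqref{rho}, the resulting exponent is
\[
\rho(k^2+k+1)\le D\binom{k+m}{m}k(k+2)\le5D^2wk\binom{k+m}{m}.
\]

From now on suppose that $k\ge4Dw$, and put $I=\lfloor k/(2D)\rfloor$. Then $I\ge w$ and $4D(I-w+1)>k$. We use the directions
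\[
\bh_\nu=(y_1-\nu y_0,\ y_2,\ \dots,\ y_m)\qquad(1\le\nu\le4D),
\]
which have length $m$. Let $\cR_{\nu,i}$ be the subspace of $R_k$ spanned by the $\bh_\nu^{\bj}R_i$ with $|\bj|=k-i$.

We begin by showing that
\begin{equation}\label{span}
R_k=\cR_{1,I}+\dots+\cR_{4D,I}.
\end{equation}
This is an apolarity argument, of the type used in \cite{FOS}. Since $R$ is generated over $S$ in degrees at most $w$, it is enough to prove for $0\le v\le w$ that $S_{k-v}$ is spanned by the spaces $\bh_\nu^{\bj}S_{I-v}$ with $|\bj|=k-I$. Let $\phi$ be a linear functional on $S_{k-v}$ that vanishes on all of them, and consider the form $\Phi(y)=\phi(y^{k-v})$ on $S_1$. The entries of $\bh_\nu$ span a hyperplane $H_\nu\subset S_1$. For $h\in H_\nu$, the binomial theorem shows that $\Phi(h+xy_0)$ vanishes to order greater than $I-v$ at $x=0$. Hence $\Phi$ is divisible by the $(I-v+1)$-th power of a linear form defining $H_\nu$. The $4D$ hyperplanes are distinct and $4D(I-v+1)>k$, so $\Phi=0$. Thus $\phi=0$, and \eqref{span} follows.

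Now fix $\nu$, write $\bh=\bh_\nu$, and let $\mathfrak a$ be the ideal of $R$ generated by the entries of $\bh$. The ring $R/\mathfrak a$ has $D$ homogeneous generators as a module over $\Q[y_0]$, so each of its graded pieces has dimension at most $D$. For each $i$ with $1\le i\le I$, choose $v_1,\dots,v_r\in L_1$ whose $i$-th powers form a basis of $(R/\mathfrak a)_i$. Here $r\le D$, and both $r$ and the $v_a$ depend on $\nu$ and $i$. There are a natural number $\kappa$ and integral forms $\psi_1,\dots,\psi_r$ of degree $i$ such that
\begin{equation}\label{psi}
\kappa g^i\equiv\psi_1(g)v_1^i+\dots+\psi_r(g)v_r^i\pmod{\mathfrak a}\qquad(g\in L_1).
\end{equation}
Put
\[
\Delta_i(g_1,\dots,g_r)=\det\bigl(\psi_{a'}(g_a)\bigr)_{1\le a,a'\le r}.
\]
This is an integral form of degree $i$ in each of its arguments, and $\Delta_i(v_1,\dots,v_r)=\kappa^r$.

Call a tuple $(g_1,\dots,g_D,g_1',\dots,g_D')\in\cG^{2D}$ \emph{good} for $\nu$ if, for each $i$ with $1\le i\le I$, the integers $\Delta_i=\Delta_i(g_1,\dots,g_r)$ and $\Delta_i'=\Delta_i(g_1',\dots,g_r')$ satisfy
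\begin{equation}\label{good}
|\Delta_i|\ge(X/Q)^{ir},\qquad\Delta_i'\ne0,\qquad\gcd(\Delta_i,\Delta_i')\le\kappa^rQ^{ir}.
\end{equation}
We claim that any dense set $G$ contains at least $(X^d/(2\mu))^{2D}$ good tuples.

To prove this, fix a natural number $U\le X^{O(1)}$, and choose $g_1,\dots,g_D$ from $G$ in succession. For $0\le a\le r$, write
\[
\Delta_{i,a}=\Delta_i(g_1,\dots,g_a,v_{a+1},\dots,v_r),
\]
so that $\Delta_{i,0}=\kappa^r$. When choosing $g_a$, we require for every $i$ with $r\ge a$ that
\begin{equation}\label{step}
|\Delta_{i,a}|\ge|\Delta_{i,a-1}|(X/Q)^i,\qquad\gcd(\Delta_{i,a},U)\le\gcd(\Delta_{i,a-1},U)\,Q^i.
\end{equation}
As $g_a$ runs along a progression $g+xv_a$, the quantity $\Delta_{i,a}$ is an integral polynomial in $x$ of degree $i$. Its leading coefficient is $\Delta_{i,a-1}$, which is non-zero by the previous step. Lemma \ref{values} therefore shows that \eqref{step} excludes only $O(X^{d-\eps/2}/\mu)$ elements of $\cG$. At least $X^d/(2\mu)$ choices of $g_a$ remain. Carry out this process with $U=1$ to choose the $g_a$. Then repeat it with $U=\prod_{i}|\Delta_i|$ to choose the $g_a'$. The resulting tuples satisfy \eqref{good}, and the claim follows.

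Let $\cP$ be the set of tuples made up of one good tuple for each $\nu$, taken with direction $\bh_\nu$. Then $M=8D^2$ and $|\cP|\ll X^{dM}$, so condition (ii) of Lemma \ref{reduction} holds.

To verify condition (i), let $\cB$ be the intersection occurring there. We form the sequence $b_l$ as follows. For each $\nu$ in turn, list first the elements $\bh_\nu^{\bj}$ with $|\bj|=k$. Then, for $i=1,\dots,I$ in turn, list the elements $v_{a'}^i\bh_\nu^{\bj}$ with $1\le a'\le r$ and $|\bj|=k-i$. For these $\bj$ one has
\begin{equation}\label{lower}
\bh_\nu^{\bj}(\mathfrak a\cap R_i)\subseteq\cR_{\nu,i-1}.
\end{equation}
It follows by induction that the elements listed for $\nu$ up to stage $i$ span $\cR_{\nu,i}$. By \eqref{span}, the whole sequence spans $R_k$.

When $b_l=\bh_\nu^{\bj}$, take $u_l=u_l'=b_l$ and $A_l=A_l'=Z_l=1$. Now let $b_l=v_{a'}^i\bh_\nu^{\bj}$. By \eqref{psi} and Cramer's rule, there are integers $n_a\ll X^{i(r-1)}$ with
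\[
n_1g_1^i+\dots+n_rg_r^i\equiv\Delta_iv_{a'}^i\pmod{\mathfrak a}.
\]
Put $u_l=(n_1g_1^i+\dots+n_rg_r^i)\bh_\nu^{\bj}$, $A_l=\Delta_i$ and $Z_l=X^{ir}$. Then \eqref{lower} gives $u_l\equiv A_lb_l\pmod{V_{l-1}}$, and for $\beta\in\cB$ we have
\[
\|\beta(u_l)\|\ll X^{i(r-1)}X^{i-k}=Z_lX^{-k}.
\]
Define $u_l'$ and $A_l'=\Delta_i'$ in the same way from the $g_a'$. Since $ir\le ID\le k/2$, the hypotheses of Lemma \ref{triangular} are satisfied. By \eqref{good}, each of the $\rho$ factors in its conclusion is $O(Q^k)$. So (i) holds with $E=K$.

Since $2W_m+1\le2k\binom{k+m}{m}$, the exponent supplied by Lemma \ref{reduction} is
\[
8D^2(2W_m+1)+K\le17D^2k\binom{k+m}{m}.
\]
This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MVT}]
Let $\lambda$ run over the powers of $2$ in $[1,X^{1/2}]$. Since $|F(\alpha)|\ll X^d$, we have
\[
\int_\T|F(\alpha)|^p\,d\alpha\ll X^{dp-p/2}+\sum_\lambda(X^d/\lambda)^p\mes\cE(\lambda).
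\]
In both cases $p_0\ge2K$, so the first term is at most $X^{dp-K}$. By Lemmas \ref{curvelemma} and \ref{generallemma}, each of the $O(\log X)$ summands is $O(X^{dp-K+2p_0\eps})$. As $\eps$ was arbitrary, the theorem follows.
\end{proof}

\section{Local Densities and Endgame}\label{sec3}

We prove Theorems \ref{main} and \ref{curves} together. Let $p_0$ be the relevant exponent from Theorem \ref{MVT}. Since $d\le D(m+1)$ in general, and $d=\ell+1$ for rational curves, the hypotheses of either theorem give
\begin{equation}\label{sbound}
s\ge p_0+d>2K.
\end{equation}
By orthogonality,
\[
N_s(X)=\int_\T\prod_{i=1}^sF(c_i\alpha)\,d\alpha.
\]
H\"older's inequality and Theorem \ref{MVT} show that, for any set $J$ of at least $p_0$ indices,
\begin{equation}\label{holder}
\int_\T\prod_{i\in J}|F(c_i\alpha)|\,d\alpha\ll X^{d|J|-K+\eps}.
\end{equation}

Fix a basis of $L_k$, and use it to give coordinates to $\T$, $\Hom(L_k,\Z)$ and $\Hom(L_k,\R)$. Put $\delta=1/(2\rho+4)$. The major arcs $\mathfrak N$ are the union of the disjoint boxes
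\[
\{\alpha\in\T:\ |\alpha-\ba/q|\le X^{\delta-k}\}\qquad(1\le q\le X^\delta,\ \ \ba\bmod q,\ \ (q,\ba)=1),
\]
and the minor arcs are $\mathfrak n=\T\setminus\mathfrak N$. We also fix $h_1,\dots,h_\rho\in L_1$ whose $k$-th powers form a basis of $R_k$, and a natural number $\kappa$ with
\begin{equation}\label{kappa}
\kappa L_k\subseteq\Z h_1^k+\dots+\Z h_\rho^k.
\end{equation}
Because \eqref{holder} is sharp up to $X^\eps$, any power saving on the minor arcs will do.

\begin{lemma}\label{minor}
For some $\eta>0$ one has
\[
\int_{\mathfrak n}\prod_{i=1}^s|F(c_i\alpha)|\,d\alpha\ll X^{sd-K-\eta}.
\]
\end{lemma}

\begin{proof}
Let $\alpha\in\mathfrak n$, and put $P=X^{\delta/(2\rho)}$. By Dirichlet's theorem, each $c_1\alpha(h_a^k)$ lies within $P/(q_aX^k)$ of a reduced fraction with denominator $q_a\le X^k/P$. Suppose that $q_a\le P$ for every $a$. Then by \eqref{kappa}, the integer $q=|c_1|\kappa q_1\cdots q_\rho$ satisfies $q\ll X^{\delta/2}$ and $\|q\alpha(b)\|\ll X^{\delta/2-k}$ for each basis element $b$ of $L_k$. This would imply that $\alpha\in\mathfrak N$. Hence $q_a>P$ for some $a$.

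Split $F(c_1\alpha)$ into $O(X^{d-1})$ sums over progressions with common difference $h_a$. Each is a Weyl sum of length $O(X)$ with leading coefficient $c_1\alpha(h_a^k)$. Weyl's inequality \cite[Lemma 2.4]{Vau} gives $F(c_1\alpha)\ll X^{d+\eps}P^{-2^{1-k}}$. Now apply \eqref{holder} to the other $s-1$ factors.
\end{proof}

For the major arcs, define
\[
S(q,\ba)=\sum_{g\in L_1/qL_1}e(\ba(g^k)/q)\qquad\text{and}\qquad u(\gamma)=\int_{[-1,1]^d}e(\gamma(g^k))\,dg.
\]
The singular series and singular integral are
\[
\mathfrak S=\sum_{q=1}^\infty\sum_{\substack{\ba\bmod q\\(q,\ba)=1}}\prod_{i=1}^sq^{-d}S(q,c_i\ba)\qquad\text{and}\qquad\mathfrak J=\int_{\R^\rho}\prod_{i=1}^su(c_i\gamma)\,d\gamma.
\]

\begin{lemma}\label{major}
Both $\mathfrak S$ and $\mathfrak J$ converge absolutely, and
\[
\int_{\mathfrak N}\prod_{i=1}^sF(c_i\alpha)\,d\alpha=\mathfrak S\mathfrak JX^{sd-K}+O(X^{sd-K-\delta}).
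\]
\end{lemma}

\begin{proof}
For $(q,\ba)=1$ and $\gamma\in\R^\rho$ we have
\begin{equation}\label{local}
S(q,c_i\ba)\ll q^{d-1/k+\eps}\qquad\text{and}\qquad u(c_i\gamma)\ll(1+|\gamma|)^{-1/k}.
\end{equation}
By multiplicativity, it suffices to prove the first bound when $q$ is a prime power. In that case \eqref{kappa} shows that $\gcd(q,\ba(h_a^k))\le\kappa$ for some $a$. We replace $g$ by $g+xh_a$, average over $x$ modulo $q$, and apply Hua's estimate \cite[Theorem 7.1]{Vau} to the sum over $x$. For the second bound, choose $a$ with $|\gamma(h_a^k)|\gg|\gamma|$. Then apply van der Corput's $k$-th derivative test along lines parallel to $h_a$.

By \eqref{sbound} we have $s/k>2\rho\ge\rho+3$. It follows from \eqref{local} that $\mathfrak S$ and $\mathfrak J$ converge absolutely, and that truncating them to $q\le X^\delta$ and $|\gamma|\le X^\delta$ introduces errors $O(X^{-\delta})$.

When $\alpha=\ba/q+\beta\in\mathfrak N$, sorting $g$ into residue classes modulo $q$ gives
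\[
F(c_i\alpha)=X^dq^{-d}S(q,c_i\ba)\,u(c_iX^k\beta)+O(X^{d-1+2\delta}).
\]
Since $\mes\mathfrak N\ll X^{(2\rho+1)\delta-K}$, the error terms contribute $O(X^{sd-K-1+(2\rho+3)\delta})$, which is $O(X^{sd-K-\delta})$. The main terms give $X^{sd-K}$ times the product of the truncated series and integral.
\end{proof}

The constant $\sigma=\mathfrak S\mathfrak J$ is the product of the real and $\varpi$-adic densities of solutions of \eqref{system}. In view of the absolute convergence, it is positive whenever \eqref{system} has a non-singular solution over $\R$ and over every $\Q_\varpi$ (see \cite{Bir62} and \cite{Sch}). We construct such solutions from disjoint blocks of variables, using an argument of Davenport and Lewis \cite{DL} for each block.

\begin{lemma}\label{positive}
Under the conditions for positivity in Theorem \ref{main} or Theorem \ref{curves}, one has $\sigma>0$.
\end{lemma}

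\begin{proof}
Choose $v_1,\dots,v_B\in L_1$ with
\begin{equation}\label{onto}
v_1^{k-1}R_1+\dots+v_B^{k-1}R_1=R_k.
\end{equation}
In general we take $B=\rho_{k-1}$, and let the $v_b^{k-1}$ form a basis of $R_{k-1}$. For the rational normal curve we take $B=k$ and $v_b=1+bt^\ell$. The $v_b^{k-1}$ then span the same space as $1,t^\ell,\dots,t^{\ell(k-1)}$, so that \eqref{onto} again holds. In both cases the hypothesis on $s$ gives $s\ge4kB+4k^2$.

Fix a completion of $\Q$. Suppose that there are disjoint sets of indices $J_1,\dots,J_B$ such that each equation $\sum_{i\in J_b}c_iz_i^k=0$ has a non-trivial solution in it. Put $g_i=z_iv_b$ for $i\in J_b$, and $g_i=0$ for all other $i$. This is a solution of \eqref{system}, and by \eqref{onto} the derivative of the system at this point is surjective. So it suffices to find the sets $J_b$.

Over $\R$ we use pairs of indices, whose coefficients are taken to have opposite signs if $k$ is even.

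Over $\Q_\varpi$, any $4k^2$ indices include $4k$ for which the $v_\varpi(c_i)$ are congruent modulo $k$. We can therefore select $B$ disjoint sets of this kind. After rescaling, it remains to solve $c_1z_1^k+\dots+c_{4k}z_{4k}^k=0$ non-trivially when the $c_i$ are units. Put $q=\varpi^{v_\varpi(k)+1}$ if $\varpi$ is odd, and $q=2^{v_2(k)+2}$ if $\varpi=2$. Any $\varpi$-adic integer congruent to $1$ modulo $q$ is a $k$-th power. Let $H$ be the group of $k$-th powers in $(\Z/q\Z)^\times$. If $\varpi$ is odd then $|H|\ge2q/(3k)$, and if $\varpi=2$ then $q\le4k$. In either case $1+(4k-1)|H|\ge q$. By Chowla's extension of the Cauchy--Davenport theorem \cite[Lemma 2.14]{Vau}, the sum of the sets $\{0\}\cup c_iH$ with $i<4k$ is the whole of $\Z/q\Z$. We may therefore choose $z_1,\dots,z_{4k-1}$ with
\[
-c_{4k}^{-1}\sum_{i<4k}c_iz_i^k\equiv1\pmod q.
\]
The left hand side is then $z_{4k}^k$ for some unit $z_{4k}$, as required.
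\end{proof}

Lemmas \ref{minor}, \ref{major} and \ref{positive} give the formula \eqref{AF} and the assertions about $\sigma$. It remains to discard the solutions in which the $g_i$ do not span $R_1$. In any such solution $g_1,\dots,g_d$ are linearly dependent, and there are $O(X^{d^2-1})$ possibilities for these. For each possibility, it follows from orthogonality, \eqref{sbound} and \eqref{holder} that there are $O(X^{d(s-d)-K+\eps})$ choices for the remaining $g_i$. The solutions in question therefore number $O(X^{sd-K-1+\eps})$. This completes the proofs of Theorems \ref{main} and \ref{curves}.

Finally, all the error terms in Lemmas \ref{minor} and \ref{major} were estimated in absolute value. We may therefore insert a factor $e(-\alpha(f))$, for any $f\in L_k$. With the same number of variables, the number of representations $f=c_1g_1^k+\dots+c_sg_s^k$ with $|g_i|\le X$ is then
\[
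\mathfrak S(f)\,\mathfrak J(X^{-k}f)\,X^{sd-K}+O(X^{sd-K-\tau}),
\]
uniformly in $f$. Here $\mathfrak S(f)$ and $\mathfrak J(f)$ are defined by inserting $e(-\ba(f)/q)$ and $e(-\gamma(f))$ in $\mathfrak S$ and $\mathfrak J$. This is the asymptotic formula in Waring's problem for the ring $R$, with a number of summands of the correct order of magnitude in $k$.

\end{document}
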